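\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Top}{\mathrm{Top}}\newcommand{\OO}{\mathrm O}
\newcommand{\Emb}{\mathrm{Emb}}\newcommand{\Str}{\mathrm{Str}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Harr}{\mathrm{Harr}}\newcommand{\GH}{\mathrm{GH}}
\newcommand{\cM}{\mathcal M}\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}\newcommand{\sG}{\mathsf G}\newcommand{\sB}{\mathsf B}
\newcommand{\sint}{{\textstyle\int}}
\newcommand{\circled}[1]{\textcircled{\scriptsize #1}}
\newtheorem{bigthm}{Theorem}\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
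\theoremstyle{definition}\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Diffeomorphisms of discs and graph homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge8$ we determine, in all degrees, the rational homotopy groups of the diffeomorphism group of the $d$-disc relative to its boundary. They consist of Pontryagin--Weiss classes, the homology of Kontsevich's graph complex and, for odd $d$, the algebraic $K$-theory of the integers. We deduce the rational homotopy groups of $B\Top(d)$ and of the concordance spaces of even-dimensional discs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Smooth disc bundles}
A smooth $D^d$-bundle with trivialised boundary is topologically trivial, by the Alexander trick. The classifying space $B\Diff_\partial(D^d)$ therefore records only smooth phenomena. For $d\ne4$, Morlet's equivalences \cite[Essay V]{KS}
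\begin{equation}\label{morlet}
B\Diff_\partial(D^d)\simeq\Omega^d_0\big(\Top(d)/\OO(d)\big),\qquad B\Diff^{\mathrm{fr}}_\partial(D^d)_0\simeq\Omega_0^d\Top(d)
\end{equation}
show that its homotopy groups are the higher coefficient groups in the obstruction theory for smoothing families of $d$-manifolds. This paper computes these groups rationally.

\subsection{Rational homotopy groups of $B\Diff_\partial(D^d)$}
Three families of classes have been found so far.

\subsubsection*{\circled{1} Algebraic $K$-theory}
In the concordance stable range, Farrell and Hsiang \cite{FH} identified $\pi_k(B\Diff_\partial(D^d))_\Q$ with $K_{k+1}(\Z)_\Q$ for odd $d$ and with zero for even $d$.

\subsubsection*{\circled{2} Graph classes}
Watanabe \cite{Wa} built disc bundles from trivalent graphs and detected them with Kontsevich's characteristic classes. Botvinnik and Watanabe \cite{BW} have begun to extend this to graphs of higher valence in even dimensions.

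\subsubsection*{\circled{3} Pontryagin--Weiss classes}
Weiss \cite{We2} discovered that the class $p_i$ can be nonzero on $\pi_{4i}(B\Top(d))$ when $2i\ge d$. This gives a class in $\pi_{4i-d-1}(B\Diff_\partial(D^d))_\Q$. Krannich and Kupers \cite{KK} proved that it happens for all $i$ when $d\ge6$.

\medskip
Much less was known about upper bounds. For $d=2n+1$, Krannich and Randal-Williams \cite[Theorem A]{KRW} proved that
\begin{equation}\label{old}
\pi_k(B\Diff_\partial(D^{2n+1}))_\Q\cong K_{k+1}(\Z)_\Q\oplus\begin{cases}\Q&k\equiv2n-2\ (\mathrm{mod}\ 4),\ k\ge2n-2\\0&\text{else}\end{cases}
\end{equation}
for $k<3n-7$. For $d=2n$, Kupers and Randal-Williams \cite{KuRW3,KuRW4} computed the groups up to degree about $4n$, and beyond that outside a sequence of bands, which eventually overlap.

\subsubsection{Main result}
Let $\sG_d$ be Kontsevich's graph complex. It is spanned over $\Q$ by the connected graphs whose vertices have valence at least $3$, with loops and multiple edges allowed. Edges have degree $d-1$, vertices have degree $-d$, and both are permuted with Koszul signs. Reversing an edge gives the sign $(-1)^d$. The differential is the signed sum of the contractions of the edges that are not loops. We write $\GH_k(d)=H^k(\sG_d)^\vee$, which is finite-dimensional for $d\ge4$.

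\begin{bigthm}\label{A}
For $n\ge4$ and all $k\ge1$ there are isomorphisms
\begin{align*}
\pi_k(B\Diff_\partial(D^{2n+1}))_\Q&\cong\GH_k(2n+1)\oplus K_{k+1}(\Z)_\Q\oplus\begin{cases}\Q&k\equiv2n+2\ (\mathrm{mod}\ 4),\ k\ge2n+2\\0&\text{else,}\end{cases}\\
\pi_k(B\Diff_\partial(D^{2n}))_\Q&\cong\GH_k(2n)\oplus\begin{cases}\Q&k\equiv2n-1\ (\mathrm{mod}\ 4),\ k\ge2n-1\\0&\text{else.}\end{cases}
\end{align*}
\end{bigthm}

The class of degree $2n-2$ in \eqref{old} appears here as the theta graph. In particular we obtain the optimal range for \eqref{old} and an odd-dimensional band theorem.

\begin{bigcor}\label{B}
For $n\ge4$, the formula \eqref{old} holds for all $k\ge1$ outside $\bigcup_{m\ge2}[2m(n-1),2mn-1]$. It therefore holds for $k<4n-4$. It fails for $k=4n-4$.
\end{bigcor}

\begin{rem}
An answer of the shape of Theorem \ref{A} was proposed by Randal-Williams \cite{RW}. Our isomorphisms come from a degenerate spectral sequence; we do not prove that they are given by configuration space integrals, and we do not treat $d\le7$. The survey \cite{Ku2} points to further work on discs, apparently by Krannich and Kupers in odd dimensions, which we have not seen.
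\end{rem}

\subsection{Euclidean bundles and concordances}
Write $C(D^d)$ for the space of concordances of $D^d$.

\begin{bigcor}\label{C}
For $d\ge8$ and $k\ge2$ we have
\[
\pi_k(B\Top(d))_\Q\cong\pi_k(B\Top)_\Q\oplus\GH_{k-d-1}(d)\oplus\begin{cases}\Q&d\text{ even},\ k=d\\K_{k-d}(\Z)_\Q&d\text{ odd},\ k>d\\0&\text{else.}\end{cases}
\]
For $n\ge4$ and $k\ge1$, with $\Theta$ the theta graph, we have
\[
\pi_k(BC(D^{2n}))_\Q\cong K_{k+1}(\Z)_\Q\oplus\GH_k(2n)\oplus\big(\GH_*(2n+1)/\Theta\big)_k.
\]
\end{bigcor}

\subsection{Structure of the proof of Theorem \ref{A}}
Following \cite{KuRW3,KRW}, we compare discs with the manifolds
\[V_g=\natural^g(S^n\times D^{n+1})\quad\text{and}\quad W_{g,1}=\partial V_g\setminus\mathrm{int}(D^{2n}).\]
Those papers calculate homotopy groups of spaces of self-embeddings, and this limits their range. We replace that calculation by three steps.

\begin{enumerate}
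\item[(I)] \emph{Descent in the genus} (Sections \ref{sec:moduli} and \ref{sec:ss}). By multiple disjunction \cite{GK}, the moduli space of genus $0$ is, in any given range, the homotopy limit of a punctured cube of Torelli spaces of large genus. This gives a spectral sequence for its homotopy groups whose input is just the cohomology rings of those Torelli spaces.
\item[(II)] \emph{The second page} (Sections \ref{sec:graphs} and \ref{sec:coh}). We compute these rings using theorems of Galatius--Randal-Williams \cite{GRW} and Lobo Fernandes \cite{LF}, and resolve them by graphs with legs. Descent removes the graphs that have a leg.
\item[(III)] \emph{Degeneration} (Section \ref{sec:deg}). With $S^3\times D^{d-3}$ in place of the disc, the spectral sequence acquires a summand of hairy graphs. This summand degenerates by the work of Fresse--Turchin--Willwacher \cite{FTW} on long knots. Moving the handles around $S^3$ then exhibits every graph class as the image of a hairy one.
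\end{enumerate}

To our knowledge (I) and (III) are new. For $W_{g,1}$, the ring in (II) is due to Kupers--Randal-Williams \cite{KuRW1,KuRW3}, whose method we follow, and its resolution to Felder--Naef--Willwacher \cite{FNW}; see also \cite{KuRW4}. Other debts are recorded where they occur.

\section{Moduli spaces and Torelli spaces}\label{sec:moduli}
This section introduces the spaces we use. Its results are a finiteness statement (Proposition \ref{bounded}) and a disjunction statement (Proposition \ref{disj}).

\begin{conv}
We fix $n\ge4$ and $d\in\{2n,2n+1\}$. Homology and cohomology are rational. A statement holds \emph{stably} if, for each $J$, it holds in degrees $\le J$ for all large $g$. A map to a cohomology ring is defined stably if it is defined modulo classes of degree $>J$.
\end{conv}

\subsection{Framed triads}
A \emph{triad} is a compact $d$-manifold $N$ with a decomposition $\partial N=\partial^hN\cup\partial^vN$, where $\partial^hN=\emptyset$ if $d$ is even. A \emph{framing} of it is a framing of $\partial^hN$ together with a framing of $N$ which restricts to the former followed by the inward normal.

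For a compact domain $X\subset\R^4$, the product $X\times[0,1]^{d-4}$ is a framed triad. For odd $d$ its part $\partial^h$ is the face on which the last coordinate vanishes. We write $M^0$, $M^x$, $M^1$ for the cases
\[X=\{|y|\le\tfrac12\},\qquad X=\{\tfrac13\le|y|\le2\},\qquad X=\{|y|\le2\},\]
and $M$ for any of the three. Let $x\in H^3(M^x)$ be pulled back from the generator of $H^3(S^3)$. Translation by $p\in S^3$ gives framed embeddings
\begin{equation}\label{incl}
M^0\xrightarrow{\ +p\ }M^x\subset M^1
\end{equation}
whose composite is an isotopy equivalence.

Embed $V_1\subset\R^{2n+1}$ in the standard way. The Gauss map $W_{1,1}\to S^{2n}$ is nullhomotopic, so the Euclidean framing deforms to a framing of the triad $(V_1,W_{1,1},D^{2n})$. Boundary connected sum then frames $(V_g,W_{g,1},D^{2n})$. Let $Q_g$ be this triad if $d$ is odd, and $W_{g,1}$ if $d$ is even. We put $N_g=M\natural Q_g$, attaching $Q_g$ along a small cube in the face $X\times\{0\}\times[0,1]^{d-5}$. For odd $d$ we let the cube meet $\partial^hM$, so that $\partial^hN_g$ is the manifold $N_g$ of dimension $2n$.

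A \emph{structure} on $N=N_g$ is a framing together with a map $N\to M$. The standard structure uses a retraction of $Q_g$ onto the attaching cube. Let $\Str(N)$ be the space of structures that are standard on $\partial^vN$, and let
\[\cM(N)\subset\Str(N)/\!/\Diff_{\partial^v}(N)\]
be the component of the standard structure. Let $\cL(N)$ be the variant in which everything is fixed on all of $\partial N$. For odd $d$ it is a component of the homotopy fibre in
\begin{equation}\label{fib}
\cL(N)\longrightarrow\cM(N)\longrightarrow\cM(\partial^hN).
\end{equation}
The map to $M$ does not affect rational homotopy groups, since $H^{\le3}(N,\partial^vN)=H^{\le3}(N,\partial N)=0$. We have $\cL(M^0)\simeq B\Diff^{\mathrm{fr}}_\partial(D^d)_0$. The embeddings \eqref{incl} induce maps between these moduli spaces, and the composite is an equivalence.

\subsection{Mapping class groups}\label{sec:mcg}
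The graded vector spaces
\[U^a=H^n(N_g,\partial^vN_g),\qquad U^b=H^{d-n}(N_g,\partial N_g)\]
are dual under $\lambda(u,u')=\int_{N_g}uu'$. We put $U=U^a=U^b$ for even $d$ and $U=U^a\oplus U^b$ for odd $d$. Let $\Lambda_g=\pi_1\cM(N_g)$ and let $\Gamma_g$ be its image in $\mathrm{GL}(U^a)$. The \emph{Torelli space} $\cT(N_g)$ is the corresponding $\Gamma_g$-cover of $\cM(N_g)$. By \eqref{incl}, the group $\Gamma_g$ does not depend on $M$.

We use the following facts for $M=M^0$ and large $g$; see \cite[Sections 2.3, 2.4, 2.7]{KRW} and \cite[Section 8]{KuRW2}.
\begin{itemize}
\item For even $d$, the group $\Gamma_g$ has finite index in $\OO_{g,g}(\Z)$ or $\mathrm{Sp}_{2g}(\Z)$. The image of $\pi_1\cM(M^0)$ is central in $\Lambda_g$ and has finite index in $\pi_1\cT(N_g)$.
\item For odd $d$, the group $\Gamma_g$ has finite index in $\mathrm{GL}_g(\Z)$. The action on $H_n(W_{g,1})$ gives an equivariant homomorphism $\pi_1\cT(N_g)\to(U^a)^{\otimes2}$ with finite kernel.
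\end{itemize}
In \cite{KRW} the part $\partial^hV_g$ carries no framing of its own. Forgetting it has homotopy fibre a union of components of $\mathrm{Map}_\partial(W_{g,1},\Omega S^{2n})$. This space has finite $\pi_0$ and $\pi_1$, so the second statement is unaffected.

Borel \cite{Bo} showed that $H^*(B\Gamma_g)$ is stably a free graded-commutative algebra on classes $\sigma$. For even $d$ we take the signature classes, one in each degree $4i-2n>0$. For odd $d$ there is one in each degree $4i+1\ge5$. He also showed that for each $i$ and each summand $V$ of $U^{\otimes i}$ the map
\begin{equation}\label{borel}
H^*(B\Gamma_g)\otimes V^{\Gamma_g}\longrightarrow H^*(B\Gamma_g;V)
\end{equation}
is stably an isomorphism; compare \cite[Theorem 7.3]{KRW}. We let $\sB=\sB_d$ be the graded vector space with one basis element $\bar\sigma$ of degree $|\sigma|-1$ for each $\sigma$.

\subsection{Boundedness}
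Call a sequence of groups with $\Lambda_g$-actions \emph{bounded} if there is a constant $c$ with the following property. For large $g$, the $g$th group has an invariant subnormal series of length $\le c$, in which each quotient is either finite, or abelian with rationalisation a summand of some $U^{\otimes i}$ with $i\le c$. Boundedness passes to invariant subgroups, quotients and extensions, and to duals and tensor products of rational representations. The next proof adapts \cite{KuRW2}.

\begin{prop}\label{bounded}
For $k\ge1$ the groups $\pi_k\cT(N_g)$ are bounded. For large $g$, the representation $H^k(\cT(N_g))$ is a finite sum of summands of tensor powers of $U$, with exponents bounded independently of $g$. The minimal model of $\cT(N_g)$ computes $\pi_k(\cT(N_g))_\Q$ for $k\ge2$, for large $g$ and for $g=0$.
\end{prop}

\begin{proof}
Let $Z$ be $N_g$ or $\partial^hN_g$. Let $Z'\subset Z$ be either the complement of an open disc in the fixed collar, or, for $M=M^1$, the handle $Z\cap\overline{M^1\setminus M^x}$. In both cases $Z'$ is simply connected and has handle dimension $\le\dim Z-3$ relative to $\partial_0=Z'\cap\partial Z$. Diffeomorphisms of $(Z,Z')$ act on $\Emb_{\partial_0}(Z',Z)$ by conjugation. We first show that the homotopy groups of this space are bounded in positive degrees.

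By embedding calculus \cite{We1,GW}, $\pi_k$ is computed by a stage of the Taylor tower that depends only on $k$ and $d$. The $j$th layer is a relative section space over the unordered configurations of $j$ points in $Z'$. Its fibre is the frame bundle of $Z$ for $j=1$, and the total fibre of a cube of ordered configuration spaces of $Z$ for $j\ge2$. The Federer spectral sequence therefore builds the homotopy groups of the layer, rationally, from subquotients of
\[H^*(Z'^j,\Delta)\otimes\pi_*(\text{fibre}),\]
where $\Delta$ consists of the tuples with a repeated entry or an entry in $\partial_0$. Stratifying by diagonals builds the first factor from tensor powers of $H^*(Z',\partial_0)$. It likewise builds the homology of the configuration spaces of $Z$ from tensor powers of $H_*(Z)$. These configuration spaces are simply connected, so their rational homotopy groups are subquotients of the free Lie algebra on their desuspended reduced homology. The number of terms in each of these steps is independent of $g$, and $H_*(Z)$ and $H^*(Z',\partial_0)$ are bounded. This proves the claim. The same spectral sequence shows that the homotopy groups of the spaces of structures are bounded.

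Let $M=M^0$. For $k\ge2$, combine the claim with \eqref{fib} and the fibre sequences
\[\Diff_\partial(D^{\dim Z})\to\Diff_\partial(Z)\to\Emb_{\partial_0}(Z',Z).\]
The fibres here have trivial action, and have finitely generated homotopy groups by \cite{Ku1}. For $k=1$ use Section \ref{sec:mcg}. For $M=M^x$, map to the moduli space for $M^1$. The homotopy fibre is built from spaces of structures and spaces of embeddings of the handles $Z'$, so this case follows as well.

Hence the Postnikov tower of $\cT(N_g)$ refines to a tower with fibres $K(C,k)$, where $C$ is finite or abelian of finite rank, and $\pi_1\cT(N_g)$ acts trivially on their rational cohomology. Induction up this tower gives the statement about minimal models, and shows that $H^k(\cT(N_g))$ is bounded. The extensions in this $\Gamma_g$-module split by \eqref{borel} in degree $1$. Finally, $\cT(N_0)=\cM(M)$ is an $H$-space under stacking, and its rational homotopy groups are finite-dimensional by the same fibre sequences.
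\end{proof}

\subsection{Cubes of Torelli spaces}\label{sec:cubes}
Let $T$ be a finite set of \emph{colours}. Attach to $M$ one copy $Q^i$ of $Q_g$ for each $i\in T$, along small cubes centred at points $(p_i,0,t_i)$ with distinct $t_i$. For $S\subset T$, let $N_S$ be the union of $M$ and the $Q^i$ with $i\in S$. Let $U_S=\bigoplus_{i\in S}U_i$ be its space $U$. Extension by the identity gives a strictly commutative cube of based spaces $\cT_S=\cT(N_S)$, with $\cT_\emptyset=\cM(M)$. We write $\cT^0_\bullet$ for the case $M=M^0$ with all $p_i=0$, and $\cT^x_\bullet$ for the case $M=M^x$ with all $p_i$ equal to a base point $p_0\in S^3$.

\begin{prop}\label{disj}
The total homotopy fibre of $\cT_\bullet$ has $\pi_j=0$ for $2\le j\le|T|(n-2)-d$.
\end{prop}

\begin{proof}
In these degrees we may replace $\cT_S$ by $\Str(N_S)/\!/\Diff_{\partial^v}(N_S)$. The cube $\Str(N_S)$ of section spaces is cartesian. It remains to treat $B\Diff_\partial(Z_S)$, where $Z_S$ is $N_S$ or $\partial^hN_S$. Let $Z^i=Q^i\cap Z_T$. Isotopy extension gives fibre sequences
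\[\textstyle\Diff_\partial(Z_S)\to\Diff_\partial(Z_T)\to\Emb\big(\bigsqcup_{i\notin S}Z^i,Z_T\big),\]
where the embeddings are fixed on $\partial Z_T$. Goodwillie and Klein \cite{GK} prove that for $|T|\ge2$ disjoint submanifolds of relative handle dimensions $q_i\le m-3$ in an $m$-manifold, the cube on the right is $(3-m+\sum_i(m-q_i-2))$-cartesian. In our situation $m-q_i=n$, which gives the claim.
\end{proof}

We also need a version over a parameter space $P$. The cubes above are the case $P=*$. For $M=M^x$ we may take $P=S^3$ and declare each colour to be \emph{fixed} or \emph{moving}. Over $p\in P$ we then use $p_i=p_0$ for the fixed colours and $p_i=p$ for the moving ones. Translations preserve the framing, so each $N_S$ becomes a bundle of triads with structure over $P$. Applying $\cM$ and $\cT$ fibrewise gives cubes $\cM_S$ and $Y_S$ of spaces over $P$, with compatible sections.

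If all colours are fixed, then $Y_\bullet=P\times\cT^x_\bullet$. If all are moving, then \eqref{incl} gives a map of cubes over and under $P$
\begin{equation}\label{phi}
\phi\colon P\times\cT^0_\bullet\longrightarrow Y_\bullet.
\end{equation}
We write $R=H^*(P)$, and $z\in H^3(S^3)$ for the generator. For $P=*$ we put $z=0$ and $Y_\bullet=\cT_\bullet$.

\section{A descent spectral sequence}\label{sec:ss}
This section turns Proposition \ref{disj} into a spectral sequence.

For a map $A\to A'$ of commutative dg algebras, let $\Harr(A;A')$ be the normalised Harrison complex, graded cohomologically. It preserves quasi-isomorphisms. If $A$ is a Sullivan algebra, its natural map to the K\"ahler differentials $\Omega_A\otimes_AA'$ is a quasi-isomorphism. If $A\to A'$ has a section, put
\[\Harr(A/A')=\Harr(A;A')/\Harr(A';A').\]

Let $A(-)$ denote polynomial forms. For a cube $Y_\bullet$ of connected spaces over and under $P$, form the total complex of the $\Harr(A(Y_S)/A(P))$ for $S\ne\emptyset$, lowering degrees in the summand $S$ by $|S|-1$. Filter it by word length plus $|S|$. The filtration is exhaustive and bounded below, so it gives a convergent spectral sequence $E_r(Y_\bullet)$, with differentials of degree $+1$ and
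\begin{equation}\label{E2}
E_2(Y_\bullet)=H\big(\mathrm{Tot}_{S\ne\emptyset}\Harr(H^*(Y_S)/R)\big).
\end{equation}
It has the following properties.
\begin{itemize}
\item It is contravariant for maps of cubes and covariant for inclusions of sets of colours.
\item A bounded range of $E_2$ depends only on a bounded range of the rings $H^*(Y_S)$.
\item Classes coming from $H^*(Y_{\{i\}})$ have the lowest filtration, so they are permanent cycles.
\item $E_r(P\times\cT_\bullet)\cong R\otimes E_r(\cT_\bullet)$ for $r\ge2$, by the K\"unneth formula for Harrison homology.
\end{itemize}
For a single colour and $P=*$ we get a spectral sequence $E_r(\cT(N_g))$. By Proposition \ref{bounded} it converges to $\pi_j(\cT(N_g))_\Q^\vee$ in degrees $j\ge2$.

\begin{prop}\label{descent}
For large $g$, the spectral sequence $E_r(\cT_\bullet)$ converges to $\pi_j(\cM(M))_\Q^\vee$ in degrees $3\le j\le|T|(n-2)-d$.
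\end{prop}

\begin{proof}
For a based space $Y$, let $Y_\Q$ be the derived space of algebra maps $A(Y)\to\Q$. The algebra $A(S^1)$ is equivalent to the square-zero extension $\Q\oplus\Q[-1]$. Hence $\Omega Y_\Q$ is naturally equivalent to the derived space of chain maps $\Harr(A(Y)/\Q)\to\Q[-1]$. For $j\ge2$, the group $\pi_j$ of the total fibre of $(\cT_\bullet)_\Q$ is therefore dual to $H^j$ of the total Harrison complex of the whole cube, with $S=\emptyset$ unshifted.

By Proposition \ref{bounded} and the five lemma, this group is also $\pi_j\otimes\Q$ of the total fibre of $\cT_\bullet$. It vanishes for $2\le j\le|T|(n-2)-d$ by Proposition \ref{disj}. So in the stated range the total complex over $S\ne\emptyset$ has the cohomology of $\Harr(A(\cT_\emptyset)/\Q)$.
\end{proof}

\section{Graph complexes}\label{sec:graphs}
Here we construct the algebras that will resolve $H^*(Y_S)$, and analyse their part without legs.

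\subsection{Graphs with legs}
A \emph{block} is a set of at least two half-edges, each of type $a$ or $b$. If $M=M^x$, it may in addition carry one \emph{hair}. For odd $d$ we require at least one half-edge of type $b$; for even $d$ the types are ignored. A block is \emph{passing} if it has exactly two half-edges, of different types when $d$ is odd. It is \emph{trivial} if it is passing and has no hair.

A \emph{graph} consists of finitely many nontrivial blocks, called vertices, and some disjoint pairs of half-edges, called edges. Each edge has an $a$-end and a $b$-end. The remaining half-edges are \emph{legs}, labelled multilinearly by $U^a$ or $U^b$ according to their type. The valence of a vertex counts its half-edges and its hair.

To fix degrees and signs, write a graph as a product of a symbol $e$ of degree $-1$ for each edge and an expression $\int x^\epsilon u_1\cdots u_k$ for each vertex. Here $\int$ has degree $-d$, and the hair $x$ has degree $3$. Each $u_i$ is either a label or one of the ends $\mathbf a_e,\mathbf b_e$ of an edge, which have degrees $n$ and $d-n$. Symbols are reordered by the Koszul rule. For even $d$, exchanging the names $\mathbf a_e$ and $\mathbf b_e$ gives the sign $(-1)^n$.

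Under disjoint union, graphs span a free graded-commutative algebra $\cG(U)$ on the connected graphs. Choose bases $a_j$ of $U^a$ and $b_j$ of $U^b$ with $\lambda(b_j,a_k)=\delta_{jk}$. The differential is
\[\delta=\sum_e\frac{\partial}{\partial e}\,(\mathrm{contract}_e-\mathrm{cut}_e).\]
Cutting substitutes $\sum_ja_j\otimes b_j$ for $\mathbf a_e\otimes\mathbf b_e$. Contraction is zero if $e$ is a loop, and otherwise replaces $(\int\alpha\,\mathbf a_e)(\int\mathbf b_e\,\beta)$ by $\int\alpha\beta$, with $x^2=0$. Operations on different edges commute, so $\delta^2=0$. Since $\delta$ lowers the number of edges, $\cG(U)$ is a Sullivan algebra. Let $\cC(U)$ be its complex of indecomposables.

Charge the degree of each symbol $e$ to its $a$-end if $d$ is odd, and equally to its two ends if $d$ is even. Consider a vertex with $k$ half-edges, $q$ of them of type $b$, and $\epsilon$ hairs. It contributes at least
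\[(n-1)(k-2)+2q-3+3\epsilon\quad(d\text{ odd}),\qquad(n-\tfrac12)(k-2)-1+3\epsilon\quad(d\text{ even})\]
to the degree. Both numbers are at least $\max(1,2(k-2))$. So $\cG(U)$ is connected and of finite type, and
\begin{equation}\label{degree}
\text{a connected graph with $m$ legs has degree at least $2m-4$.}
\end{equation}

For a finite set $I$ of typed elements, let $U^I$ be the corresponding tensor product of copies of $U^a$ and $U^b$. The next argument is that of \cite{FNW}.

\begin{lem}\label{resolution}
Stably, the cohomology of $\Hom_{\Gamma_g}(U^I,\cG(U))$ has a basis indexed by the partitions of $I$ into blocks. A partition gives the product of its nontrivial blocks, viewed as graphs without edges, with a factor $\lambda$ for each trivial block.
\end{lem}

\begin{proof}
By the fundamental theorems of invariant theory, the complex is stably spanned by graphs in which the legs and the elements of $I$ are matched in pairs, subject only to the sign rules. Regard two matched legs as a dashed edge, and two matched elements of $I$ as a trivial block. Cutting turns an ordinary edge into a dashed one.

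Filter by the total number of edges of both kinds. For a fixed underlying graph, the associated graded is obtained by taking coinvariants under a finite group from a tensor product of acyclic complexes, one for each edge. So only the graphs without edges contribute.
\end{proof}

\subsection{Graphs without legs}
Let $\cC^h_d\subset\cC(0)$ be the summand with $h$ hairs. Let $\sG_d^h$ be the variant of $\sG_d$ with $h$ hairs of degree $3$, which count towards the valence. Two hairs at one vertex give zero by symmetry, so $\cC_{2n}^h=\sG^h_{2n}$. A superscript $+$ denotes the sum over $h>0$. The \emph{loop order} of a connected graph is its first Betti number.

\begin{thm}[Harer, Chan--Galatius--Payne]\label{vanishing}
Consider the variant of $\sG_{2n}$ with loop order $\ell\ge1$ and $j\ge0$ numbered legs. Its cohomology vanishes in the degrees given by graphs with fewer than $2\ell-2+j$ edges.
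\end{thm}

Indeed, the case $(\ell,j)=(1,1)$ is trivial. In the other cases, \cite{CGP} identifies the cohomology with $e$ edges with the top weight part of $H^{6\ell-6+2j-e}$ of the moduli space of curves of genus $\ell$ with $j$ marked points. That space has no rational cohomology above degree $4\ell-4+j$ \cite{Ha}.

The second half of the next proof is a variant of the theorems of Willwacher \cite{Wi} and \v Zivkovi\'c \cite{Zi} on oriented and sourced graphs.

\begin{prop}\label{odd}
$H(\cC^h_{2n+1})\cong H(\sG^h_{2n+1})\oplus H(\sG^h_{2n})$ for every $h\ge0$.
\end{prop}

\begin{proof}
Enlarge $\cC=\cC^h_{2n+1}$ to a complex $\cD$ by allowing vertices of valence $\ge3$ that have no half-edge of type $b$. A vertex of valence $2$ has two $b$-ends, so no two such vertices are adjacent. Erasing them leaves a graph $\gamma$ with all valences $\ge3$; let $V$ and $E$ be its sets of vertices and edges. The original graph is recorded by the set $\beta$ of half-edges of $\gamma$ of type $b$, which contains at most one half of each edge. Thus $\beta$ is a possibly empty simplex in the join $\Delta$ of $|E|$ copies of $S^0$.

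Filter by $|V|$. In the associated graded, the differential adds one element to $\beta$. Apart from the order of the hairs, an orientation is an ordering of $V$ and of the edges not meeting $\beta$. So $\gamma$ contributes the $\mathrm{Aut}(\gamma)$-coinvariants of
\[\det(\text{hairs})\otimes\det V\otimes\det E\otimes\widetilde C^*(\Delta).\]
Since $\Delta$ is a sphere, the cohomology is spanned by any choice of directions on the edges, and reversing one gives a sign. Hence the map $\cD\to\sG^h_{2n+1}$ which kills graphs with a vertex of valence $2$ is a quasi-isomorphism.

For $\cD/\cC$ we must replace $\Delta$ by $\bigcup_{v\in V}\Delta_v$, where $\Delta_v$ is spanned by the half-edges not at $v$. The intersection of all the $\Delta_v$ is empty. An intersection over a nonempty proper subset of $V$ is a cone, since some edge has exactly one end in that subset. Sending a half-edge to its vertex therefore gives an equivalence from $\bigcup\Delta_v$ to the boundary of the simplex on $V$. The reduced cohomology is $\det V$, and it occurs for $|\beta|=|V|-1$. So the first page for $\cD/\cC$ is $\sG^h_{2n}$ with degrees lowered by one.

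To find its differential, choose $v\in V$. The generator belonging to $\gamma$ is represented by the sum $c_v(\gamma)$ of all $\beta$ that map bijectively to $V\setminus\{v\}$. An ordering of $E$ orients each term: put $v$ first, and replace each edge meeting $\beta$ by the vertex at its $b$-end. Now let $e$ be an edge joining distinct vertices $v$ and $w$, and order it first. It can be contracted in exactly those terms of $c_v(\gamma)$ in which it has its $b$-end at $w$. Up to a universal sign the result is $c_{[e]}(\gamma/e)$. The differential is thus that of $\sG^h_{2n}$. The complexes split by loop order, and in each loop order the first page has only one row. So $H^k(\cD/\cC)\cong H^{k+1}(\sG^h_{2n})$.

It remains to show that $H^k(\cD)\to H^k(\cD/\cC)$ vanishes. Fix the loop order $\ell$. It is positive, since a leaf of a tree would need two hairs. Put $w=2\ell-2+h$. A graph in $\sG^h_{2n+1}$ has degree $2n(\ell-1)+3h-|V|$, and $|V|\le w$. A graph in $\sG^h_{2n}$ has degree $2n(\ell-1)+3h-|E|$, and cohomology occurs only for $|E|\ge w$ by Theorem \ref{vanishing}. So in loop order $\ell$ the groups $H^k(\sG^h_{2n+1})$ and $H^{k+1}(\sG^h_{2n})$ are never both nonzero.
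\end{proof}

\subsection{Cubes of algebras}\label{sec:models}
In the setting of Section \ref{sec:cubes}, put
\[\cA_S=R\otimes\mathrm{Sym}(\sB)\otimes\cG(U_S).\]
Let $\lambda^{\mathrm{mov}}_S$ be the part of $\lambda$ belonging to the moving colours in $S$. Define an $R$-algebra map $\varepsilon_S\colon\cA_S\to R$ by
\[\varepsilon_S(\sint xuu')=(-1)^dz\,\lambda^{\mathrm{mov}}_S(u,u'),\]
sending all other generators to zero. Let $\tau$ be the graph with one passing vertex, one hair and one loop. We give $\cA_S$ the differential $\delta$, except that we replace $\delta\tau$ by $\delta\tau-\varepsilon_S(\delta\tau)$. It still squares to zero, because $\tau$ occurs in no differential.

For $S\subset S'$, define $\cA_{S'}\to\cA_S$ by projecting all labels to $U_S$, and adding $(-1)^dz\lambda^{\mathrm{mov}}_{S'\setminus S}(u,u')$ to the image of $\int xuu'$. This is a chain map. For $\tau$ this holds by construction. For any other generator, the added term matters only when a cut splits off a factor $\int xuu'$ with both labels outside $U_S$. The other factor then also has a label outside $U_S$, so it maps to a multiple of $z$, and $z^2=0$. We obtain a cube of augmented dg algebras over $R$.

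Now let all colours be moving, and write $\cA^0_S$ for the algebra belonging to $M^0$ and $P=*$. Define an $R$-algebra map
\[\varphi\colon\cA_S\longrightarrow R\otimes\cA^0_S\]
by substituting $z$ for $x$. This may create a trivial block. We read $\int uu'$ on its own as the number $\lambda(u,u')$, and any other connected graph with a trivial block as zero.

\begin{lem}\label{hair}
The map $\varphi$ is a map of cubes of augmented dg algebras. For $S=\emptyset$ it induces a surjection $H(\cC^1_d)\to z\cdot H(\cC^0_d)$.
\end{lem}

\begin{proof}
Compatibility with restrictions and augmentations follows from the definitions. Compatibility with $\delta$ is clear unless the graph has a single hair, at a passing vertex $v$ which meets an edge. There are three cases. If $v$ meets two edges, their contractions give the same graph with opposite signs. If $v$ meets an edge and a leg, the contraction and the cut of this edge cancel. In both cases all other terms are sent to zero. In the third case the graph is $\tau$, and the modified $\delta\tau$ is sent to zero by construction.

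For a graph $\gamma\in\cC^0_d$ of loop order $\ell$, put
\[s(\gamma)=\frac1{2\ell-2}\sum_v(\mathrm{val}(v)-2)\cdot(\gamma\text{ with a hair at }v).\]
The numbers $\mathrm{val}(v)-2$ add when an edge is contracted, and they sum to $2\ell-2>0$. So $s$ is a chain map of degree $3$, and $\varphi s(\gamma)=z\gamma$ if the hair is written first.
\end{proof}

The fact that graph homology splits off hairy graph homology is due to Turchin and Willwacher \cite{TW}.

\section{Cohomology of Torelli spaces}\label{sec:coh}
The aim of this section is the following result.

\begin{thm}\label{model}
For $S\ne\emptyset$ there are stably defined quasi-isomorphisms $\cA_S\to H^*(Y_S)$ of augmented $R$-algebras. They are natural in $S$, and under them $\phi^*$ corresponds to $\varphi$.
\end{thm}

\begin{cor}\label{page}
Stably $E_2(\cT(N_g))\cong\sB\oplus H(\cC(U))$. For large $g$ and in degrees $\le|T|-5$,
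\[E_2(Y_\bullet)\cong R\otimes\big(\sB\oplus H(\cC(0))\big).\]
The latter isomorphism is compatible with inclusions of sets of colours, and it identifies $\phi^*$ with the map induced by $\varphi$.
\end{cor}

\begin{proof}
By Theorem \ref{model}, we may replace the Harrison complexes in \eqref{E2} by the indecomposables of $\cA_S$ over $R$. This gives the first claim. As graded modules the indecomposables are $R\otimes(\sB\oplus\cC(U_S))$, and the maps in the cube project the labels. Decompose them according to the set of colours occurring among the labels. This shows that the total complex of the whole cube is quasi-isomorphic to the subcomplex at $S=T$ of graphs in which every colour occurs, with degrees lowered by $|T|$. By \eqref{degree}, this lies in degrees $\ge|T|-4$. Below that degree, the total complex over $S\neq\emptyset$ therefore has the cohomology of the term $S=\emptyset$.
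\end{proof}

\subsection{Characteristic classes}
Let $E\to\cM_S$ be the universal bundle of triads, and let $x\in H^3(E)$ come from the map to $M$. The lowest nonzero cohomology groups of $(N_S,\partial^vN_S)$ and $(N_S,\partial N_S)$ are $U^a$ and $U^b$. So there are unique classes
\[\eta^a\in H^n(E,\partial^vE;(U^a)^\vee),\qquad\eta^b\in H^{d-n}(E,\partial E;(U^b)^\vee)\]
that are tautological on the fibres. To a block with set of half-edges $J$ and $\epsilon$ hairs we associate the fibre integral
\[\textstyle\kappa_{J,\epsilon}=\int x^\epsilon\prod_{j\in J}\eta^{\mathrm{type}(j)}\in H^*(\cM_S;(U^J)^\vee).\]
For a trivial block this is $\lambda$. Over $Y_S$ the coefficients are constant. There each label $u$ has a canonical extension $\tilde u$ to the total space, and $\kappa_{J,\epsilon}$ has components $\int x^\epsilon\tilde u_1\cdots\tilde u_k$.

\subsection{Twisted cohomology}
We need the following special case of the theorems on stable moduli spaces. Let $B$ be a simply connected space. Consider framings of $N_g$ together with maps $N_g\to B$, fixed on $\partial^vN_g$. For odd $d$, require $\partial^hN_g$ to map to a given simply connected subspace $B^\partial$. For even $d$, put $B^\partial=\emptyset$.

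\begin{thm}[Galatius--Randal-Williams, Lobo Fernandes]\label{stable}
For $d=2n$, assume that $N_g\to B$ is $n$-connected. For $d=2n+1$, assume that $\partial^hN_g\to B^\partial$ is $n$-connected and that $N_g\cup_{\partial^hN_g}B^\partial\to B$ is $(n+1)$-connected. Then in the colimit over $g$, the Pontryagin--Thom map from the corresponding component of the moduli space to a component of $\Omega^{\infty+d}\Sigma^\infty(B/B^\partial)$ is a homology isomorphism. For even $d$, the homology also stabilises with $g$.
\end{thm}

The even case is \cite[Corollary 1.8]{GRW}. The odd case is \cite[Theorem B and Section 7]{LF}, which extends \cite{BP}. The rational cohomology of the colimit is thus the free algebra on the fibre integrals of a basis of $H^{>d}(B,B^\partial)$.

\begin{prop}\label{twisted}
Stably, $H^*(\cM(N_g);(U^I)^\vee)$ has a basis consisting of the products $\prod\kappa_{J,\epsilon}$, one for each partition of $I$ into blocks. In particular $\cM(N_g)$ is stably acyclic.
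\end{prop}

\begin{proof}
For $i\in I$, let $U^{(i)}$ be $U^a$ or $U^b$ according to the type of $i$, and let $m_i$ be its degree. Take $B=M\times\prod_iK(\Q,m_i+1)$. For odd $d$, let $B^\partial$ be the product of $M$ and the factors of type $a$. Let $\cM^I$ be the component of the moduli space in which the additional maps are nullhomotopic. The hypotheses of Theorem \ref{stable} hold, because $N_g\simeq M\vee\bigvee S^n$, the inclusion $B^\partial\subset B$ is $(n+1)$-connected for odd $d$, and $(N_g,\partial^hN_g)$ then has only $(n+1)$-cells.

The fibre of $\cM^I\to\cM(N_g)$ is $\prod_iK(U^{(i)},1)$. Let $\alpha_i$ be the pullback of the $i$th fundamental class to the relative cohomology of the universal bundle. It vanishes on fibres. It is therefore the pairing of $\eta^{\mathrm{type}(i)}$ with a unique class $\iota_i\in H^1(\cM^I;U^{(i)})$, and $\iota_i$ restricts to the fundamental class of $K(U^{(i)},1)$. By the Leray--Hirsch theorem, pairing with $\prod\iota_i$ identifies $H^*(\cM(N_g);(U^I)^\vee)$ with the part of $H^{*+|I|}(\cM^I)$ on which $(\Q^\times)^I$ acts by the product of the coordinates.

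In the colimit, this part has a basis of products of classes $\int x^\epsilon\prod_{j\in J}\alpha_j$ of positive degree, where the sets $J$ partition $I$. For odd $d$ each $J$ must contain an element of type $b$. The degree is positive if $|J|\ge2$, and is at most $4-n\le0$ otherwise. So these are the partitions into blocks. The class attached to a block is, up to sign, the pairing of $\kappa_{J,\epsilon}$ with $\prod_{j\in J}\iota_j$.

This proves the statement in the colimit. To pass to large $g$, use Theorem \ref{stable} for even $d$ and Lemma \ref{stability} below for odd $d$. That lemma uses Theorem \ref{model} only for even $d$.
\end{proof}

\subsection{Proof of Theorem \ref{model}}
Fix a degree bound. Let $L=\prod K(\Q,|\sigma|)$, taken over the Borel classes up to a sufficiently large degree. By Proposition \ref{twisted}, the groups $H^*(\cM_S,P)$ vanish stably. So the composite $\cM_S\to B\Gamma_{g|S|}\to L$ has a nullhomotopy relative to $P$, unique up to homotopy. It defines a map $Y_S\to\Omega L$, and hence classes $\bar\sigma\in H^*(Y_S,P)$. By uniqueness these are compatible with the maps in the cube, with \eqref{incl} and with $\phi$. By restriction they also give classes $\bar\sigma$ on $\cM(M)$.

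Define $\cA_S\to H^*(Y_S)$ using these classes on $\sB$. Send $\int x^\epsilon u_1\cdots u_k$ to the fibre integral $\int x^\epsilon\tilde u_1\cdots\tilde u_k$, and send graphs with an edge to zero.

\smallskip\noindent\emph{It is a chain map.} Only connected graphs with exactly one edge need checking. Suppose first that the edge is not a loop. Choose a point or $3$-sphere $K\subset\partial^vM$, away from the attaching cubes, with $K\simeq M$. Over $Y_S$, the module $H^*(E,Y_S\times K)$ is free over $H^*(Y_S)$ on the $\tilde a_j$. So every $\beta\in H^*(E,\partial^vE)$ equals $\sum_j\tilde a_j\int\tilde b_j\beta$ in $H^*(E)$. For $\alpha\in H^*(E,\partial E)$ this gives the required identity
\[\sint\alpha\beta=\sum_j\big(\sint\alpha\tilde a_j\big)\big(\sint\tilde b_j\beta\big).\]

Suppose next that the edge is a loop and that the set $I$ of legs is nonempty. The cut graph gives a class in $H^*(\cM_S;(U^I)^\vee)$ of degree at least $\sum m_i$. By Proposition \ref{twisted} and the Serre spectral sequence over $P$, this group vanishes stably above degree $\sum m_i+6-d$. So the class is zero.

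Finally, the image of the cut of $\tau$ comes from $H^3(\cM_S)=H^3(P)$. It is therefore determined by its restriction to the section. This restriction is its value under $\varepsilon_S$, by the next paragraph.

\smallskip\noindent\emph{It is natural.} Over $Y_S$, the bundle for $S'\supset S$ is the union of the bundle for $S$ with trivial $Q^i$-bundles. By uniqueness, the classes $\tilde u$ are sums of classes supported in these pieces. A fibre integral is thus a sum over the pieces. On a trivial $Q^i$-bundle, the class $x$ equals $z$ if $i$ is moving and $0$ otherwise. So the only nontrivial block with nonzero integral over this piece is $\int xuu'$, for $i$ moving, and its integral is $(-1)^dz\lambda(u,u')$ for $u,u'\in U_i$. This is the formula of Section \ref{sec:models}. The same calculation applies to the section. After pulling back along $\phi$, the $\tilde u$ are supported in the translate of the bundle for $M^0$, and there $x=z$. So $\phi^*$ corresponds to $\varphi$.

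\smallskip\noindent\emph{It is a quasi-isomorphism.} By the Leray--Hirsch theorem for $Y_S\to P$ we may take $P=*$ and $N_S=N_g$. Let $F$ be the homotopy fibre of $B\Gamma_g\to L$. By \eqref{borel} and the Eilenberg--Moore spectral sequence, $H^*(F;V)$ is stably $V^{\Gamma_g}$, in degree $0$, for the modules $V$ appearing in \eqref{borel}. The chosen nullhomotopy gives a fibre sequence
\[\cT(N_g)\longrightarrow\cM(N_g)\times\Omega L\longrightarrow F.\]
By Proposition \ref{bounded}, its Serre spectral sequence with coefficients in $(U^I)^\vee$ is stably concentrated in one column. Restriction to the fibre is therefore stably an isomorphism
\[H^*(\cM(N_g);(U^I)^\vee)\otimes\mathrm{Sym}(\sB)\cong\Hom_{\Gamma_g}\big(U^I,H^*(\cT(N_g))\big).\]
By Proposition \ref{twisted} and Lemma \ref{resolution}, our map becomes a stable quasi-isomorphism after applying $\Hom_{\Gamma_g}(U^I,-)$. In a given range of degrees, its source and target are sums of summands of the $U^I$ with $|I|$ bounded independently of $g$. This proves the theorem.\qed

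\subsection{Homological stability in odd dimensions}
\begin{lem}\label{stability}
For odd $d$, the groups $H_k(\cM(N_g);U^I)$ stabilise with $g$.
\end{lem}

\begin{proof}
Attach the $g$ copies of $V_1$ at a configuration of points in a $(2n-1)$-disc. The ordered configuration spaces are simply connected, so the spaces in \eqref{fib} become functors from the category FI of finite sets and injections to the based homotopy category. Call a rational FI-module \emph{good} if it is finitely generated after discarding finitely many values of $g$. Good modules are closed under subquotients, extensions and tensor products, and their structure maps are eventually injective \cite{CEF}. We have already seen that the colimit of the groups in the lemma is finite-dimensional. So it suffices to show that they form a good module.

By \eqref{borel} and the Serre spectral sequence over $B\Gamma_g$, it is enough that $H_*(\cT(N_g))$ be good in each degree. By the Postnikov tower, this follows from two claims: the modules $\pi_k(\cT(N_g))_\Q$ are good for $k\ge2$, and $\pi_1\cT(N_g)$ has a natural finite normal series whose quotients have good homology. The fundamental group acts unipotently on all these modules, with bounded length, so the local coefficients cause no difficulty. We prove both claims using \eqref{fib}.

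For the base, the even case of Corollary \ref{page} shows that each higher rational homotopy group is a subquotient of a finite sum of tensor powers of $H_n(\partial^hN_g)$. So it is good. Moreover $H^1(\cT(\partial^hN_g))=\sB^1_{2n}$ has dimension at most $1$. By Proposition \ref{bounded}, the kernel of $\pi_1\cT(\partial^hN_g)\to(\sB^1_{2n})^\vee$ therefore has a finite series with finite or torsion abelian quotients. All its subgroups are rationally acyclic.

For the fibre, view $N_g$ with its structure as the complement in $M$ of $g$ parallel thickened $n$-discs. This is a product with an interval, so $\cL(N_g)$ is an $H$-space. Filling in the discs extends $\pi_k(\cL(N_g))_\Q$, for $k\ge1$, to an FI$\sharp$-module. By \cite{CEF} it is then a sum of modules induced from $\Sigma_j$-modules $W_j$, and has dimension $\sum_j\binom gj\dim W_j$. This dimension grows at most polynomially, by Proposition \ref{bounded} and \eqref{fib}. Hence $W_j=0$ for large $j$, and the module is good.

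The first claim now follows from the long exact sequence of \eqref{fib}. For the second, filter $\pi_1\cT(N_g)$ by the image of $\pi_1\cL(N_g)$ and the preimage of $\pi_1\cT(\partial^hN_g)$. The first two quotients are covered by the preceding paragraphs. The last is a subgroup of $(U^a)^{\otimes2}$.
\end{proof}

\section{Degeneration}\label{sec:deg}
In this section we show that the spectral sequence for $\cT^0_\bullet$ degenerates, and deduce the following.

\begin{thm}\label{main}
For $k\ge3$, the classes $\bar\sigma$ give a surjection $\pi_k(\cM(M^0))_\Q\to(\sB_d^k)^\vee$ whose kernel has the dimension of $H^k(\cC^0_d)$.
\end{thm}

We write $\ker\bar\sigma$ for the subspace of $\pi_*(\cM(M))_\Q$ on which all the classes $\bar\sigma$ vanish.

\subsection{Graph classes die under stabilisation}
The first paragraph of the next proof is the argument of Naef and Willwacher \cite{NW} for the stable injectivity of the Johnson homomorphism.

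\begin{lem}\label{die}
Let $d$ be even, $j\ge2$ and $g$ large. Then $\pi_j(\cM(M))_\Q\to\pi_j(\cM(N_g))_\Q$ vanishes on $\ker\bar\sigma$.
\end{lem}

\begin{proof}
We work stably. The differential of $\cG(U)$ preserves the weight $w=\sum_v(\mathrm{val}(v)-2)$, which is positive on generators. By Lemma \ref{resolution}, $H(\cG(U))$ is concentrated in graphs without edges. So $H(\cC(U))$ is the Harrison homology of this algebra, with $e$ edges corresponding to word length $e+1$. It therefore lies in the region $e<w$. By Theorem \ref{vanishing} and the filtration by loop order, the quotient of $\cC(U)$ by the subcomplex of trees has no cohomology in that region. Hence $H(\cC(U))$ is spanned by cocycles made of trees.

By Koszulness of the commutative operad, these trees may be taken to be trivalent. A trivalent tree with $m$ legs and $h$ hairs has degree $(n-1)m+2h+3-2n$. The element $-1$ in the Zariski closure of $\Gamma_g$ acts on it by $(-1)^m$, and acts trivially on $\sB$, which lies in odd degrees. So each eigenspace of $-1$ in $E_2(\cT(N_g))$ lies in degrees of one parity. The differentials are $\Lambda_g$-equivariant, so they vanish.

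Now take two colours. Every tree has a leg. So a cocycle of trees labelled in one colour restricts to itself on the Torelli space of that colour, and to zero on that of the other. Thus
\[\pi_j(\cT_{\{1,2\}})_\Q^\vee\longrightarrow\pi_j(\cT_{\{1\}})_\Q^\vee/\sB\ \oplus\ \pi_j(\cT_{\{2\}})_\Q^\vee/\sB\]
is surjective, since it is so on associated gradeds. Given $\xi\in\pi_j(\cT_{\{1\}})_\Q^\vee$, lift $(\xi,0)$ and restrict the lift to $\cT_\emptyset$ along the two routes. This shows that $\xi$ restricts to a combination of the $\bar\sigma$, which is the dual of the claim.
\end{proof}

\begin{cor}\label{connecting}
Let $d$ be odd and $j\ge3$. The connecting map $\pi_j(\cM(\partial^hM))_\Q\to\pi_{j-1}(\cL(M))_\Q$ of \eqref{fib} has kernel $\ker\bar\sigma$.
\end{cor}

\begin{proof}
As in \cite[Section 6]{KRW}, the framed embedding $V_g\subset D^{2n+1}$ gives $\cL(M)\to\cL(N_g)$ a left homotopy inverse. By naturality of \eqref{fib} and Lemma \ref{die}, the connecting map vanishes on $\ker\bar\sigma$.

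Conversely, we show that the classes $\bar\sigma$ of $\cM(\partial^hM)$ vanish on $\cM(M)$. The group $\pi_1\cM(N_g)$ acts on $H_n(\partial^hN_g)$ through a group $G$ that preserves a Lagrangian. The signature classes are multiples of the components of $\mathrm{ch}(\xi^+)-\mathrm{ch}(\xi^-)$, where $\xi^\pm$ are the definite subbundles of the associated flat hermitian bundle. Over $BG$ both subbundles are isomorphic to the quotient by the Lagrangian, so $BG\to L$ is nullhomotopic. Since $\cM(N_g)$ is stably acyclic, the resulting based nullhomotopy on $\cM(N_g)$ agrees with the one pulled back from $\cM(\partial^hN_g)$. The map $\cM(M)\to BG$ is constant, so the claim follows.
\end{proof}

\subsection{Long knots}
Let $\overline\Emb_\partial(D^m,D^d)$ be the homotopy fibre of the map from embeddings to immersions. For $d-m\ge3$, Fresse, Turchin and Willwacher identify its rational homotopy groups with hairy graph homology \cite{FTW}; see also \cite[Section 4]{KRW}. We take $m=d-4$. Their complex then consists of the dual of $\sG_d^+$ and one further graph, which has no vertices and contributes only in degree $7-d<0$.

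\begin{thm}[Fresse--Turchin--Willwacher]\label{knots}
For $j\ge2$ we have
\[\pi_j(\overline\Emb_\partial(D^{d-4},D^d))_\Q\cong H^j(\sG^+_d)^\vee.\]
\end{thm}

\begin{prop}\label{hairy}
Fix $j\ge3$. For $|T|$ large, and then $g$ large, all elements of $H^j(\cC^+_d)\subset E_2(\cT^x_\bullet)$ are permanent cycles.
\end{prop}

\begin{proof}
Let $\pi_j^+\cM$ be the kernel of the split surjection $\pi_j(\cM(M^x))_\Q\to\pi_j(\cM(M^1))_\Q$, and define $\pi^+_j\cL$ likewise. Disregarding the map to $M$, isotopy extension identifies the base component of the fibre of $\cL(M^x)\to\cL(M^1)$ with that of
\[\mathrm{hofib}\big(\Emb_{\partial_0}(D^4\times D^{d-4},D^d)\to\Omega^{d-4}\OO(d)\big)\simeq\overline\Emb_\partial(D^{d-4},D^d).\]
So $\dim\pi_j^+\cL=\dim H^j(\sG^+_d)$ by Theorem \ref{knots}. For even $d$ this says
\begin{equation}\label{count}
\dim\pi_j^+\cM=\dim H^j(\cC^+_d).
\end{equation}
For odd $d$, consider the $+$-part of the long exact sequence of \eqref{fib}. The classes $\bar\sigma$ are pulled back from the moduli space of $\partial^hM^1$, so the connecting maps of this part vanish by Corollary \ref{connecting}. Hence $\dim\pi_j^+\cM=\dim H^j(\sG^+_{2n+1})+\dim H^j(\sG^+_{2n})$. This is again \eqref{count}, by Proposition \ref{odd}.

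By \eqref{incl}, the map of spectral sequences $E_r(\cT^x_\bullet)\to E_r(\cT^0_\bullet)$ is split surjective. On the second page it sets $x=0$. Its kernel is therefore a spectral sequence with second page $H(\cC^+_d)$, and by Proposition \ref{descent} it converges to $(\pi^+_j\cM)^\vee$ in degree $j$. By \eqref{count}, no nonzero differential leaves degree $j$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $k$. Let $T_{\mathrm{fix}}$ and $T_{\mathrm{mov}}$ be sets of fixed and of moving colours, both large compared with $k$ and $d$, and let $g$ be large compared with them. Let $Y^{\mathrm{fix}}_\bullet$, $Y^{\mathrm{mov}}_\bullet$ and $Y_\bullet$ be the cubes over $P=S^3$ belonging to these two sets and to their union. We have maps of spectral sequences
\[
R\otimes E_r(\cT^x_\bullet)\cong E_r(Y_\bullet^{\mathrm{fix}})\longrightarrow E_r(Y_\bullet)\longleftarrow E_r(Y_\bullet^{\mathrm{mov}})\xrightarrow{\ \phi^*\ }R\otimes E_r(\cT^0_\bullet).
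\]
By Corollary \ref{page}, the two middle maps are isomorphisms on $E_2$ in degrees $\le k+5$. Being bijective below a given degree and injective in that degree is preserved on passing to cohomology. So they are isomorphisms in degrees $\le k+4$ on every later page.

Let $\gamma\in H^j(\cC^0_d)$ with $j\le k$. By Lemma \ref{hair} there is a class $\gamma'\in H^{j+3}(\cC^1_d)$ with $\varphi(\gamma')=z\gamma$. By Proposition \ref{hairy}, $1\otimes\gamma'$ is a permanent cycle for $Y^{\mathrm{fix}}_\bullet$. It is therefore one for $Y^{\mathrm{mov}}_\bullet$. Its image $z\otimes\gamma$ is then a permanent cycle in $R\otimes E_r(\cT^0_\bullet)$, so $\gamma$ is one in $E_r(\cT^0_\bullet)$.

The elements of $\sB$ are permanent cycles, because they come from cohomology classes. Thus $E_\infty(\cT^0_\bullet)=\sB\oplus H(\cC^0_d)$ in degrees $\le k$. The theorem follows from Proposition \ref{descent}.\qed

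\section{Rational homotopy groups of diffeomorphism groups of discs}
We now deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{A}]
For $k\le2$ both sides vanish, by \cite[Theorem A]{KRW} and because $\sG_d$ lies in degrees $\ge d-3$. Let $k\ge3$, and put $f_k(d)=\dim\pi_k(B\Diff^{\mathrm{fr}}_\partial(D^d))_\Q$. For $d=2n$, Theorem \ref{main} gives
\[f_k(2n)=\dim\sB^k_{2n}+\dim\GH_k(2n).\]
For $d=2n+1$, Theorem \ref{main} and Proposition \ref{odd} give
\begin{equation}\label{triad}
\pi_k(\cM(M^0))_\Q\cong K_{k+1}(\Z)_\Q\oplus\GH_k(2n+1)\oplus\GH_k(2n).
\end{equation}
By Corollary \ref{connecting} and the even case, \eqref{fib} yields an exact sequence
\[0\to(\sB_{2n}^{k+1})^\vee\to\pi_k(\cL(M^0))_\Q\to\pi_k(\cM(M^0))_\Q\to\GH_k(2n)\to0.\]
Therefore
\[f_k(2n+1)=\dim\sB^{k+1}_{2n}+\dim K_{k+1}(\Z)_\Q+\dim\GH_k(2n+1).\]
In both parities the first term is $1$ if $4$ divides $k+d+1$, and $0$ otherwise.

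The map $\OO(d)\to\Top(d)$ is injective on rational homotopy groups, since the Pontryagin and Euler classes are defined for oriented topological $\R^d$-bundles. By \eqref{morlet}, it remains to subtract $\dim\pi_{k+d}(\OO(d))_\Q$ from $f_k(d)$. This dimension is $1$ if $k+d+1=4i$ with $2i<d$, and $0$ otherwise. The result is the stated formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
A graph in $\sG_{2n+1}$ of loop order $m+1$ with $v$ vertices has degree $2nm-v$, where $1\le v\le2m$. Graphs with a loop vanish by symmetry, so for $m=1$ only the theta graph remains, in degree $2n-2$. This proves the first two claims. The group $\GH_{4n-4}(2n+1)$ is the space of connected trivalent graphs with four vertices modulo the AS and IHX relations. It is nonzero, as the weight system of $\mathfrak{sl}_2$ shows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The injectivity used above gives
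\[\pi_k(B\Top(d))_\Q\cong\pi_k(B\OO(d))_\Q\oplus\pi_{k-1}(\Top(d)/\OO(d))_\Q.\]
The last summand vanishes for $k\le d+1$ by \cite[Essay V]{KS}. In higher degrees it is given by \eqref{morlet} and Theorem \ref{A}. This proves the first formula.

For the second, the cases $k\le2$ are contained in \cite[Theorem 8.1]{KRW}. Let $d=2n+1$. The map $\cM(M^0)\to BC(D^{2n})$ which forgets the structure has as fibre a union of components of $\Omega^{2n+1}S^{2n}$. This fibre has a single rational homotopy class, in degree $2n-2$. Smoothing theory identifies the inclusion of the fibre with the $(2n+1)$-fold looping of $S^{2n}\to\Top(2n+1)/\Top(2n)$. The latter is injective on rational homotopy groups, because its composite with the map to $\mathrm G(2n+1)/\mathrm G(2n)$ is a rational equivalence \cite[Section 9.1]{KRW}; here $\mathrm G(m)$ is the monoid of self-equivalences of $S^{m-1}$. So we must remove one class of degree $2n-2$, the degree of $\Theta$, from \eqref{triad}.
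\end{proof}

\end{document}
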